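# Steel's conjecture beyond the Kesten–Stigum bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mossel, Roch and Sly asked whether a phylogeny on n species can be recovered from O(log n) sites whenever ancestral states can be reconstructed, including the regime where linear estimators fail. We answer yes for the q-state symmetric model for every q, and for almost every reversible rate matrix, on arbitrary binary trees with continuous branch lengths. With discretized branch lengths, as assumed in earlier work, the answer is yes for every reversible rate matrix. We also obtain an O(log n) bound for the general Markov model, in which each edge has its own unknown transition matrix. The algorithms run in polynomial time and need only the pairwise correlation matrices of the leaves.

## 1. Introduction

### 1.1 Setting

Let T be a rooted binary tree with root ρ and n labelled leaves. A state in [q] is drawn at ρ and passed down the tree, using a transition matrix M_v on the edge above each vertex v. Let π_v be the law of the state at v. Running k independent copies (*sites*) gives a sequence σ_v ∈ [q]^k at each vertex. We observe the leaf sequences and must recover the unrooted tree T̄ obtained by suppressing ρ.

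A model is **κ-regular** if all entries of π_ρ and of every M_v are at least κ, and |det M_v| ≥ κ. All entries of every π_v are then at least κ.

A class of models is **log-learnable** if a polynomial-time algorithm recovers T̄ from k = ⌈C log n⌉ sites with probability at least 1 − 1/n, for every model in the class with n ≥ 4. Here C depends only on the class, and real arithmetic has unit cost. The order log n is optimal when all topologies are allowed, since there are (2n−5)!! trees and only q^{nk} data sets.

A *channel* is a stochastic matrix W with q rows W_i. We use three operations:

- WK, for a stochastic matrix K, is a *garbling* of W.
- W⊗W′ sends one input independently through both channels.
- E_δW replaces the output by an erasure symbol with probability δ.

Let W_v^δ be the identity if v is a leaf. If v has children u and w, let

$$W_v^\delta=E_\delta(M_uW_u^\delta)\otimes E_\delta(M_wW_w^\delta).$$

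Thus W_v^0 is the channel from v to the leaves below it. For W_v^δ, each edge is cut with probability δ and only the leaves still attached to v are observed. Put

$$\operatorname{adv}(W)=\max_{i,j}\|W_i-W_j\|_1,\qquad s(W)=\min_{x\in\mathbb R^q,\ \|x\|_1=1}\|xW\|_1 .$$

In the **general time-reversible (GTR) model**, M_v = e^{t_vQ} and π_ρ = π. The rate matrix Q has positive off-diagonal entries, is reversible with respect to π, and has spectral gap γ. Let 𝒢(Q,f,g) be the class of these models with all branch lengths t_v in [f,g]. The *Kesten–Stigum bound* is g_KS = γ^{-1} ln √2. The *ancestral reconstruction threshold* is

$$g_{\rm rec}(Q)=\sup\{g:\ \inf \operatorname{adv}(W_\rho^0)>0\text{ over all trees with lengths in }(0,g]\}.$$

Call Q *equal-input* if Q_{ij} = γπ_j for i ≠ j. This covers the symmetric (Potts) models and all two-state models. For such Q, lengthening an edge or extending a leaf only garbles the data, so g_rec is the classical threshold on the complete binary tree.

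Always g_rec ≥ g_KS. The inequality is strict for symmetric models with q ≥ 5 [Sly11] and for strongly asymmetric two-state models [Mos01].

### 1.2 Previous results

Polynomially many sites suffice for all regular models [ESSW99]. Steel [Ste01] conjectured that O(log n) sites suffice for the symmetric two-state model when g < g_KS. The best known results are as follows.

- **Steel's original conjecture.** Mossel [Mos04] proved it for balanced trees. Daskalakis, Mossel and Roch [DMR11] proved it for all trees with *discretized* lengths, meaning multiples of a fixed Δ. See also [MHR13].
- **GTR below g_KS.** Roch [Roc11] obtained O(log n) with discretized lengths. Without discretization, the best bound is O(log² n), for balanced trees [MRS13]. Removing discretization on general trees is raised in [DMR11, §7.3] and [RS17].
- **Beyond g_KS.** Mossel, Roch and Sly [MRS11] obtained O(log n) for symmetric models with γg < ln 2 and q sufficiently large in terms of f and g. They require balanced trees or discretized lengths. They also proved a polynomial lower bound above the ancestral threshold.

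The paper [MRS11] poses the problem of deciding whether the threshold for tree reconstruction is the ancestral threshold, the Kesten–Stigum bound, "or perhaps another value". Roch and Sly [RS17] record it as unsettled. Peres and Roch [PR11] call the extension of Steel's conjecture to more general transition matrices a major open problem. For the general Markov model on arbitrary trees, I know of no earlier bound better than polynomial.

### 1.3 New results

**Theorem 1.** Fix a GTR rate matrix Q.

(a) Let 0 < f ≤ g < g_rec(Q). Then 𝒢(Q,f,g) is log-learnable in each of the following cases:

1. Q is equal-input.
2. Q lies outside an exceptional set that has Lebesgue measure zero for each π.
3. Q is arbitrary and g < g_KS.
4. Q is arbitrary and the lengths are restricted to multiples of a fixed Δ > 0.

(b) Let g > g_rec(Q). There are f, α > 0 such that, for infinitely many n, any method that succeeds with probability 2/3 on 𝒢(Q,f,g) needs k ≥ n^α.

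Part (a) is the new result. Part (b) adapts the lower bound of [MRS11] to our definition of g_rec, so that the two bounds meet. Two cases remain open: the critical value g = g_rec, and continuous lengths with g_KS ≤ g < g_rec for exceptional Q, if any such Q exist.

Cases 1–3 follow from a theorem that assumes no reversibility, no stationarity and no knowledge of the edge matrices.

**Theorem 2.** For all q ≥ 2 and κ, δ, c ∈ (0,1), the class of κ-regular models with s(W_v^δ) ≥ c at every vertex v is log-learnable.

**Corollary 3 (general Markov model).** Fix θ > 1/√2. Consider the κ-regular models in which Var_{π_v}(M_u h) ≥ θ² Var_{π_u}(h) for every vertex v, child u and function h. This class is log-learnable.

The constant 1/√2 cannot be lowered, already for q = 2 [Mos04].

The *correlation matrix* of two sequences is the empirical joint distribution of their letters. Following [Roc11], a method is *distance-based* if it uses only the correlation matrices of pairs of leaves.

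**Theorem 4.** All these algorithms can be made distance-based, in polynomial time, with additional failure probability e^{−Ω(n/log n)}.

### 1.4 Method

Our method resembles that of [Roc11], where pairwise correlations implicitly carry ancestral sequences. Roch reads averaging weights off correlation matrices, uses them to compute correlations between ancestors, and repeats one level higher. Linearity confines his method to g < g_KS, and the need for exact weights forces discretization.

We use a similar loop, but in place of each weight we have a compression map fitted to a correlation matrix. Three arguments make this work.

- Symmetry under permutations of the sites lets us reuse the same sites at every level (§3).
- A dynamic program assembles an arbitrary tree while keeping each ancestral estimate a function of its own branch (§4).
- The errors made at a vertex cost less information than a small erasure probability, so they do not accumulate (§5).

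Roch's weighted average, in matrix form, gives Corollary 3 (§6). Theorem 1 is proved in §7 and Theorem 4 in §8.

## 2. Comparing channels

For a vector or matrix, ‖·‖₁ is the sum of the absolute values of the entries. For channels, put ‖W−W′‖ = max_i ‖W_i−W′_i‖₁. The function s is 1-Lipschitz in this norm, and neither s nor adv increases under garbling.

For p ∈ (0,∞)^q and x ∈ ℝ^q, define

$$J_W(p,x)=\sum_y \frac{(xW)_y^2}{(pW)_y},$$

omitting zero columns. Write W ⪰ W′ if J_W ≥ J_{W′} everywhere. This is the χ² form of the "less noisy" order [MP18], used for broadcasting on trees in [GRP20]. We need four elementary facts.

**(C1)** W ⪰ WK for every garbling, by Cauchy–Schwarz.

**(C2)** If W ⪰ W′, V ⪰ V′, and M, M′ are positive stochastic matrices, then (MW)⊗(M′V) ⪰ (MW′)⊗(M′V′). To see this, replace one factor at a time using

$$J_{MW}(p,x)=J_W(pM,xM),\qquad J_{B\otimes B'}(p,x)=\sum_b J_B(p\circ b,x\circ b).$$

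Here ∘ is the coordinatewise product, and b runs over the nonzero columns of B′, which are positive in our application.

**(C3)** If p is a probability vector and m = Σx_i, then J_W(p,x) = m² + J_W(p, x−mp). So it suffices to check ⪰ for probability vectors p and zero-sum x. For these, J_{E_δW} = (1−δ)J_W.

**(C4)** For a probability vector p,

$$\|xW\|_1^2\le J_W(p,x)\le \|x\|_1\,\|xW\|_1/\min_i p_i .$$

The first inequality is Cauchy–Schwarz. The second follows from |(xW)_y| ≤ ‖x‖₁(pW)_y / min_i p_i.

**Lemma 5 (erasures absorb errors).** Suppose U ⪰ U\*, s(U\*) ≥ c, and U_{iy} ≥ κ²U_{jy} for all i, j, y. If ‖V−U‖ ≤ δc²κ⁴/3, then V ⪰ E_δU\*.

*Proof.* Fix a probability vector p and a zero-sum x. Let h_y = (xU)_y/(pU)_y, with h_y = 0 on zero columns. Then |h_y| ≤ ‖x‖₁/κ². Since a²/b ≥ 2ah − bh²,

$$J_V(p,x)\ge\sum_y\big(2(xV)_yh_y-(pV)_yh_y^2\big)\ge J_U(p,x)-3\kappa^{-4}\|V-U\|\,\|x\|_1^2 .$$

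The subtracted term is at most δc²‖x‖₁², which is at most δJ_{U\*}(p,x) by (C4). Now use U ⪰ U\* and (C3). ∎

**Quantization.** Given η > 0, partition the probability simplex on [q] into N = N(q,η) ≥ q cells of ℓ¹-diameter at most η. Take a channel B and a prior p, and let D = diag(p). Let φ send each output to the cell containing its posterior, and view φ as a 0/1 stochastic matrix. Let K be the conditional law of the output given its cell. Then

$$\|D(B-B\varphi K)\|_1\le\eta. \tag{1}$$

Indeed, column y of DB is (pB)_y times the posterior of y. Column y of DBφK is (pB)_y times an average of posteriors in the same cell.

## 3. Reusing the sites

Fix a κ-regular model. A **branch** is a component of T̄ with one edge removed. Its root is the endpoint of that edge which it contains. A branch is either a single leaf, or consists of its root and two *child branches*. Any proper sub-branch lies inside a child branch. Any two branches are disjoint, are nested, or together cover all vertices of T̄.

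For vertices a and b, let M_{ab} be the matrix of conditional probabilities of the state at b given the state at a. Let D_a = diag(π_a).

Fix a finite alphabet 𝒜 with |𝒜| ≥ q. A **message from a branch A** is a function m of the leaf sequences in A, with values in 𝒜^k, that is *equivariant*: permuting the sites permutes the entries of m in the same way. Each entry of m may depend on all sites.

If A has root a, the **empirical channel** Ŵ of m is defined as follows. The entry Ŵ_{iy} is the fraction of the sites with σ_a = i at which m = y. If there are no such sites, use a fixed default row. The channel Ŵ is random and is used only in the analysis.

**Lemma 6.** Let A and B be disjoint branches with roots a and b, and let v lie on the path from a to b. Let m and m′ be messages from A and B, with empirical channels Ŵ and Ŵ′. Let P̂ be the empirical distribution of (σ_v, m, m′), and put

$$P(i,y,z)=\pi_v(i)\,(M_{va}\hat W)_{iy}\,(M_{vb}\hat W')_{iz}.$$

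Then Pr(‖P̂−P‖₁ > ε) ≤ Ce^{−k/C}, where C depends only on q, |𝒜| and ε.

*Proof.* Condition on σ_a, σ_v and σ_b. The data in A and in B are then independent. The law of the data in A depends only on σ_a, and it is invariant under every permutation of the sites that preserves σ_a.

Condition further on Ŵ and Ŵ′. The messages remain independent. The sequences with empirical channel Ŵ form a single orbit of the permutations preserving σ_a. By equivariance, m is uniform on this orbit. The same holds for m′.

This conditional law can also be produced in two steps. First, pass all letters of σ_a and σ_b independently through Ŵ and Ŵ′. Then condition on the empirical channels being exactly Ŵ and Ŵ′.

If μ is the empirical distribution of some word in 𝒜^j, then j independent draws from μ have empirical distribution exactly μ with probability at least (j+1)^{−|𝒜|} [CT06, Theorem 11.1.4]. So the conditioning event has probability at least (k+1)^{−2q|𝒜|}.

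Before this last conditioning, P̂ is an average of independent terms with mean

$$\tilde P(i,y,z)=\sum_{j,l}\hat\nu(i,j,l)\,\hat W_{jy}\hat W'_{lz},$$

where ν̂ is the empirical distribution of (σ_v, σ_a, σ_b). By Hoeffding's inequality, ‖P̂−P̃‖₁ ≤ ε/2 except with exponentially small probability. The conditioning multiplies this probability by at most a polynomial in k.

Finally, ‖P̃−P‖₁ ≤ ‖ν̂−ν‖₁, where ν(i,j,l) = π_v(i)M_{va}(i,j)M_{vb}(i,l) is the true law of the three states. A second application of Hoeffding's inequality finishes the proof. ∎

### Distances between messages

We use the log-det distance [Ste94],

$$d(a,b)=-\tfrac12\log|\det M_{ab}\det M_{ba}|.$$

It is additive along paths. Every edge of T satisfies

$$\kappa/2\le d\le q\log(1/\kappa). \tag{2}$$

For the lower bound, a stochastic matrix has determinant at most 1 in absolute value, and at most 1−κ if all its entries are at least κ. For the upper bound, use M_{ba} = D_b^{-1}M_{ab}^⊤D_a.

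Following [ACH+11], let Φ(F) be the product of the q largest singular values of F. In Lemma 6, the (y,z)-marginal of P is F = Ŵ^⊤D_aM_{ab}Ŵ′. Hence

$$\Phi(F)=\omega\,\omega'\,e^{-d(a,b)},\qquad \omega=\big(\det D_a\,\det \hat W\hat W^\top\big)^{1/2}\ge\big(\kappa\, s(\hat W)^2/|\mathcal A|\big)^{q/2},$$

and similarly for ω′. Let F̂ be the correlation matrix of m and m′. If ‖P̂−P‖₁ ≤ ε, the singular values of F̂ and F are at most 1 and differ by at most ε. Therefore

$$|\Phi(\hat F)-\omega\omega' e^{-d(a,b)}|\le q\varepsilon. \tag{3}$$

## 4. Assembling the tree

A **cluster** is a leaf, or an unordered pair of clusters with disjoint leaf sets. The *parts* of a cluster are its two children, or the cluster itself if it is a leaf. Let T_v be the true cluster below a vertex v of T.

A **message rule** assigns to every cluster X a sequence m_X ∈ 𝒜^k, computed equivariantly and in polynomial time from the sequences at the leaves of X. Let F̂(X,Y) be the correlation matrix of m_X and m_Y, and write Φ(X,Y) = Φ(F̂(X,Y)). For v ≠ ρ, let Ŵ_v be the empirical channel from σ_v to m_{T_v}.

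Fix a message rule and a number β ∈ (0,1]. Set

$$\lambda=\tfrac12\big(\kappa\beta^2/|\mathcal A|\big)^q\kappa^{5q},\qquad\text{and fix }\ 0<\varepsilon\le \kappa\lambda/(32q). \tag{4}$$

### 4.1 The algorithm

For four clusters, put

$$\hat\Gamma[P,P'|R,R']=\log\frac{\Phi(P,P')\,\Phi(R,R')}{\Phi(P,R)\,\Phi(P',R')}.$$

The *check* [P,P′|R,R′] succeeds if these four values of Φ are at least λ and Γ̂ ≥ κ/2.

A pair (X,Y) of clusters with disjoint leaf sets is **accepted** if the following checks succeed for every ordering of children.

- **(T1)** [X₁,X₂|Y₁,Y₂], if X = {X₁,X₂} and Y = {Y₁,Y₂}.
- **(T2)** [P,P′|X″,R], whenever X = {{P,P′},X″} and R is a part of Y. The same checks are made with X and Y exchanged.

Testing children to detect collisions between subtrees is an idea from [DMR11].

A *label* of {X₁,X₂} is a pair (a,a′) of leaves, one from each child. A leaf a has label (a,a).

> **Algorithm.** Start with the pool 𝒫₀ of all leaves. For t = 1,…,n and each quadruple ι = (a,a′,b,b′) of leaves with {a,a′} ∩ {b,b′} = ∅, consider the accepted pairs (X,Y) from 𝒫_{t−1} with labels (a,a′) and (b,b′). If there are any, take one with the most leaves, breaking ties by a fixed lexicographic order, and put {X,Y} in *slot* (t,ι). Form 𝒫_t by adding these clusters to 𝒫_{t−1}. At the end, output the unrooted topology of a cluster with n leaves.

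The pool has at most n + n⁵ clusters, so the running time is polynomial. It may contain clusters that skip over branches not yet discovered. These are never deleted.

### 4.2 An ideal run

Define recursively what it means for a cluster to **sit at** a branch. A leaf a sits only at {a}. A cluster {X,Y} sits at A if X and Y sit at branches contained in different child branches of A. By induction:

(∗) A cluster that sits at A and contains every leaf of A is the rooted tree A itself.

Call (X,Y) **legal** if X and Y sit at disjoint branches. These branches are determined by any labels ι = (a,a′,b,b′) of the pair. The first, A_ι, is {a} if a = a′. Otherwise it is the branch that is rooted at the median of a, a′, b and avoids b. The second, B_ι, is defined symmetrically.

The **ideal run** is the algorithm above, restricted to pairs that are both accepted and legal.

Regard each leaf a as a slot that *fits* the branch {a}. Say that slot (t,ι) *fits* A if A_ι and B_ι lie in different child branches of A. This notion does not depend on the data. In the ideal run, the cluster in a nonempty slot sits at A exactly when the slot fits A.

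**Locality.** In the ideal run, the content of slot (t,ι) depends only on the leaf sequences in A_ι ∪ B_ι, and it is invariant under permutations of the sites.

This follows by induction on t. If A_ι and B_ι intersect, the slot is empty. Otherwise, the competing pairs come from the earlier slots that fit A_ι and B_ι. Their labels, sizes and acceptance are permutation-invariant functions of the data in these two branches.

Consequently, if a slot fits A, the message of its cluster is a message from A in the sense of §3. For an empty slot we use a constant sequence.

Let ℰ be the event that ‖P̂−P‖₁ ≤ ε in Lemma 6 for every pair of slots, every pair of disjoint branches that they fit, and every v on the path between the roots. There are O(n^{13}) cases. So Pr(ℰ) ≥ 1 − 1/(2n) when k ≥ C log n for a suitable constant C. Since ε < κ, on ℰ every state occurs in σ_v for every vertex v of T̄.

**Proposition 7.** On ℰ the following hold.

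(a) The actual run equals the ideal run, and every cluster in the pool with n leaves has topology T̄.

(b) Let v have children u and w. Suppose T_u, T_w ∈ 𝒫_{t−1}, and s(Ŵ_z) ≥ β for all proper descendants z of v. Then T_v ∈ 𝒫_t.

*Proof.* Suppose that clusters P, P′, R, R′ of the ideal run sit at branches with roots p, p′, r, r′. Suppose also that each of the four pairs used in the check has disjoint branches and Φ ≥ λ. By (3), each logarithm has error at most 2qε/λ. The factors ω cancel, so

$$|\hat\Gamma-\Gamma|\le 8q\varepsilon/\lambda\le\kappa/4,\qquad \Gamma=d(p,r)+d(p',r')-d(p,p')-d(r,r'). \tag{5}$$

Such a check therefore fails if Γ ≤ 0 and succeeds if Γ ≥ κ.

**(a)** By induction on t, it suffices to show that every accepted pair (X,Y) from the ideal pool is legal. Each part of X has a well-defined branch, and if there are two parts, their branches are disjoint. The same holds for Y. Let X′ be a part of X with branch A, and let R be a part of Y with branch B. We show that A and B are disjoint by excluding the other possibilities.

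*Suppose B ⊊ A.* Then X = {X′,X″} and X′ = {P,P′}. The branch B lies in one child branch of A. Name P′ so that its branch lies in the other. The pairs (P,P′), (X″,R), (P,X″) and (P′,R) all have disjoint branches. All four corresponding paths pass through the root of A, so Γ = 0 and (T2) fails. The case A ⊊ B is symmetric.

*Suppose A = B.* This branch is not a single leaf, because X and Y share no leaf. So neither X nor Y is a leaf. Write X = {X₁,X₂} and Y = {Y₁,Y₂} with X₁ = X′ and Y₂ = R. The four pairs in [X₁,X₂|Y₁,Y₂] have disjoint branches. Since X₁ and Y₂ have the same root, Γ = 0 and (T1) fails.

*Suppose A and B intersect and are not nested.* Then they cover T̄, and neither is a single leaf. The branch of the other part of X is disjoint from A, so it is contained in B. This has just been excluded.

So the branches of all the parts are pairwise disjoint. Trim each of them to its root. These roots become distinct leaves of a trivalent tree. If X or Y is a leaf, legality is immediate. Otherwise (T1) gives Γ > 0, and the four-point condition shows that an edge separates the two roots for X from the two roots for Y. Again the pair is legal.

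A legal pair containing all n leaves sits at the two sides of one edge. By (∗), it has topology T̄.

**(b)** In every check for (T_u,T_w), the compared branches are disjoint and their roots are at most five edges apart in T. By (2)–(4), each value of Φ is at least 2λ − qε ≥ λ. In (T1) we have Γ = 2d(u,w). In (T2), Γ is twice the length of the edge above {P,P′}. In both cases Γ ≥ κ, so the pair is accepted.

Take any labels ι of this pair. The winner of slot (t,ι) sits at the same two branches and has at least as many leaves. By (∗), it is T_v. ∎

It remains to find a message rule that keeps s(Ŵ_v) bounded below on the true clusters.

## 5. Proof of Theorem 2

Choose constants in the following order. Put

$$\beta=(1-\delta)c^2/q,\qquad \eta=\delta c^2\kappa^6\beta/(36q).$$

Take N = N(q,η) as in (1), and let 𝒜 = [N]². Then choose λ and ε as in (4), with ε ≤ η.

**The message rule.** At a leaf, encode the letter i as (i,1). For Z = {X,Y}, let X be the child containing the smallest leaf label, and let F̂ = F̂(X,Y). Choose a map φ: 𝒜 → [N] and a stochastic matrix K from [N] to 𝒜 that minimize

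$$\|\hat F-(\varphi K)^\top\hat F\|_1 .$$

This requires a constant number of linear programs of constant size. Take the first optimal φ in a fixed order. Choose (φ′,K′) in the same way for F̂^⊤. Set, site by site,

$$m_Z=(\varphi(m_X),\ \varphi'(m_Y)).$$

In words, each message is compressed so as to best preserve its correlation matrix with its sibling. The rule is equivariant, because F̂ does not depend on the order of the sites.

**Claim.** On ℰ, every vertex v of height t satisfies T_v ∈ 𝒫_t and, if v ≠ ρ,

$$\hat W_v\succeq E_\delta W_v^\delta. \tag{6}$$

Theorem 2 follows from the claim and Proposition 7(a).

*Proof of the claim.* First note that (6) implies s(Ŵ_v) ≥ β. Indeed, for uniform p, (C4) gives

$$q\|x\|_1\|x\hat W_v\|_1\ge J_{\hat W_v}(p,x)\ge(1-\delta)J_{W_v^\delta}(p,x)\ge(1-\delta)c^2\|x\|_1^2 .$$

We use induction on the height. At a leaf, Ŵ_v is noiseless, so (6) holds. Let v have children u and w. Proposition 7(b) gives T_v ∈ 𝒫_t. Suppose v ≠ ρ, and put

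$$B=M_u\hat W_u,\qquad B'=M_w\hat W_w,\qquad U=B\otimes B',\qquad F=B^\top D_vB'.$$

By induction and (C2), U ⪰ W_v^δ. Since the entries of M_u and M_w are at least κ, we have U_{iy} ≥ κ²U_{jy}. By the cofactor formula, the entries of M_w^{-1} are at most 1/κ in absolute value. Hence s(B′) ≥ κβ/q, and likewise s(B) ≥ κβ/q.

*The compression loses little.* For any stochastic matrix L on 𝒜, we have F − L^⊤F = (D_v(B−BL))^⊤B′. Hence

$$\frac{\kappa\beta}{q}\,\|D_v(B-BL)\|_1\le\|F-L^\top F\|_1\le\|D_v(B-BL)\|_1 . \tag{7}$$

By (1), some admissible L = φK makes the middle term at most η. On ℰ we have ‖F̂−F‖₁ ≤ ε, so replacing F by F̂ changes the objective by at most 2ε. The chosen L = φK therefore makes the middle term at most η + 4ε ≤ 5η. By (7),

$$\|B-BL\|\le 5q\eta/(\kappa^2\beta).$$

The same bound holds for B′ and L′ = φ′K′.

*The erasure absorbs the loss.* Let Û be the empirical channel from σ_v to the pair (m_{T_u}, m_{T_w}). On ℰ we have ‖Û−U‖ ≤ 2ε/κ. Let V be Û followed by L and L′, acting independently on the two coordinates. Then V is a garbling of Ŵ_v, and

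$$\|V-U\|\le \frac{2\varepsilon}{\kappa}+\frac{10q\eta}{\kappa^2\beta}\le\frac{12q\eta}{\kappa^2\beta}=\frac{\delta c^2\kappa^4}{3}.$$

By (C1) and Lemma 5, Ŵ_v ⪰ V ⪰ E_δW_v^δ. ∎

## 6. Matrix-valued averaging

The next lemma is the weighted average of [MP03, Roc11], with inverse matrices in place of scalar weights. Norms of functions at v are taken in L²(π_v).

**Lemma 8.** Suppose each vertex v has a space H_v of mean-zero functions. Suppose that for each child u of v, the matrix M_u maps H_u onto H_v, with ‖M_uh‖ ≥ θ‖h‖ on H_u. Let δ ∈ [0,1) satisfy r := 1/(2(1−δ)θ²) < 1. Then for h ∈ H_v and x = π_v∘h,

$$J_{W_v^\delta}(\pi_v,x)\ge(1-r)\|x\|_1^2 .$$

*Proof.* We define a statistic S_v[h] of the output of W_v^δ. At a leaf, it is h evaluated at the observed state. Otherwise,

$$S_v[h]=\frac1{2(1-\delta)}\sum_{u\text{ child of }v}\mathbf 1\{\text{the edge }vu\text{ is not cut}\}\ S_u[M_u^{-1}h].$$

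By induction, its conditional mean given state i at v is h(i). We also claim that E S_v[h]² ≤ ‖h‖²/(1−r). This holds at leaves, and conditional independence of the two summands gives

$$\mathbb E S_v[h]^2=\frac{\|h\|^2}{2}+\sum_u\frac{\mathbb E S_u[M_u^{-1}h]^2}{4(1-\delta)}\le\Big(\frac12+\frac r{1-r}\Big)\|h\|^2\le\frac{\|h\|^2}{1-r}.$$

By Cauchy–Schwarz, J ≥ ‖h‖⁴ / E S_v[h]² ≥ (1−r)‖h‖² ≥ (1−r)‖x‖₁². ∎

**Proof of Corollary 3.** Let H_v consist of all mean-zero functions, and choose δ > 0 with r < 1. Lemma 8 then covers every zero-sum x. By (C3), J ≥ (1−r)‖x‖₁²/2 for all x. By (C4), s(W_v^δ) ≥ κ(1−r)/2. Apply Theorem 2. ∎

For a GTR model with lengths at most g < g_KS, take δ = 0 and θ = e^{−γg}, and let H_v be spanned by an eigenvector of Q with eigenvalue −γ. Lemma 8 and (C4) bound ‖xW_ρ^0‖₁ below for a fixed zero-sum x. This recovers the known inequality

$$g_{\rm rec}\ge g_{\rm KS}. \tag{8}$$

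## 7. Proof of Theorem 1

### 7.1 From some information to full rank

The definition of g_rec bounds adv from below, whereas Theorem 2 needs a bound on s. We bridge the gap by merging states.

A *lumping* of Q is a partition of [q] such that the space of functions constant on blocks is Q-invariant. Replacing each state by its block gives a GTR model on the same tree with the same lengths. The partition into singletons is allowed.

**Lemma 9.** Let I ⊂ (0,∞) be compact and let δ ∈ [0,1). Suppose inf adv(W_ρ^δ) > 0 over all trees with lengths in I. Then some lumping with at least two blocks satisfies inf s(W_ρ^δ) > 0 over the same trees.

*Proof.* We use induction on q. Represent a channel W by the law μ of its likelihood vector ℓ = (W_{iy}/(πW)_y)_i, where y has law πW. This is a probability measure with mean **1** on the compact set {ℓ ≥ 0 : π·ℓ = 1}. Conversely, every such measure defines a channel with rows ℓ_i μ(dℓ). In this proof we allow these infinite output spaces.

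These measures form a weakly compact set. Since ‖xW‖₁ = ∫|x·ℓ| dμ, both adv and s are continuous on it. So is the map

$$(t,t',W',W'')\mapsto E_\delta(e^{tQ}W')\otimes E_\delta(e^{t'Q}W''),\qquad t,t'\in I. \tag{9}$$

Indeed, an edge sends ℓ to e^{tQ}ℓ, and erasure adds an atom at **1**. The product multiplies two likelihood vectors coordinatewise, normalizes, and reweights by the normalizing factor, which is bounded away from zero.

Let 𝒞 be the closure of the set of channels W_ρ^δ. Let V(W) be the linear span of the support of μ. It contains **1**. Moreover, s(W) > 0 exactly when V(W) = ℝ^q, and adv(W) > 0 exactly when dim V(W) ≥ 2.

If V(W) = ℝ^q throughout 𝒞, compactness finishes the proof. Otherwise choose W ∈ 𝒞 with V(W) of minimal dimension r. Then 2 ≤ r < q.

The channel W is not the identity, so by compactness it has the form (9) with W′, W″ ∈ 𝒞. Hence V(W) is spanned by the coordinatewise products of vectors from e^{tQ}V(W′) and e^{t′Q}V(W″). Both spaces contain **1**, so both lie in V(W). By minimality, both equal V(W). Thus V(W) contains the constants and is closed under products. It is therefore the space of functions constant on the blocks of a partition.

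The channel W′ also has minimal dimension. Iterating gives channels W^{(0)}, W^{(1)}, … in 𝒞 whose spaces all come from partitions and satisfy V(W^{(j)}) = e^{t_jQ}V(W^{(j+1)}). There are finitely many partitions, so some V = V(W^{(j)}) satisfies e^{τQ}V = V with τ > 0. Since Q is diagonalizable with real spectrum, it is a polynomial in e^{τQ}. So V defines a lumping with r blocks.

It remains to check that this lumping satisfies the hypothesis of the lemma. Choose trees S_m whose root channels converge to W^{(j)}. Given any tree T with lengths in I, replace each of its leaves by a copy of S_m. The resulting root channels converge to the channel of T with W^{(j)} applied at each observed leaf.

This limit lies in 𝒞, so its adv is at least the original infimum. The rows of W^{(j)} depend only on the block of the input. So the limit is a garbling of the lumped channel of T, and the lumped channel obeys the same lower bound. Apply the induction hypothesis. ∎

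### 7.2 Continuous lengths: cases 1–3

Let Π be the matrix with all rows equal to π, and put Q_ζ = Q + ζ(Π − Id) for ζ ≥ 0. Since QΠ = ΠQ = 0,

$$e^{tQ_\zeta}=e^{-\zeta t}e^{tQ}+(1-e^{-\zeta t})\Pi .$$

So the Q_ζ-process is the Q-process in which an edge of length t is cut with probability 1 − e^{−ζt}, with an independent restart from π below each cut.

Suppose all these cut probabilities are at least δ. Then the leaf channel for Q_ζ is a garbling of W_ρ^δ for Q: make the additional cuts, and simulate the missing subtrees. This has two consequences.

First, taking δ = 0 and using (Q_ζ)_{ζ′} = Q_{ζ+ζ′}, we see that g_rec(Q_ζ) is nonincreasing in ζ. Put

$$g^+(Q)=\lim_{\zeta\downarrow0}g_{\rm rec}(Q_\zeta).$$

Second, 𝒢(Q,f,g) is log-learnable whenever g < g⁺(Q). To see this, choose ζ > 0 with g < g_rec(Q_ζ), and put δ = 1 − e^{−ζf}. The hypothesis of Lemma 9 holds with I = [f,g]. The resulting lumped models are κ-regular for some κ > 0, so Theorem 2 applies to the lumped sequences.

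We now identify g⁺ in each case.

*Case 1.* Here Q_ζ = (1 + ζ/γ)Q. This only rescales time, so g⁺ = g_rec.

*Case 2.* Fix π and write Q_{ij} = r_{ij}π_j for i ≠ j, with r_{ij} = r_{ji} > 0. Passing to Q_ζ adds ζ to every r_{ij}. Along each line in this direction g_rec is monotone, so g⁺ = g_rec outside a countable subset of the line.

The function g_rec is Borel. Indeed, its supremum may be taken over rational g, and the infimum in its definition is upper semicontinuous in Q. By Fubini's theorem, g⁺ = g_rec almost everywhere.

*Case 3.* The spectral gap of Q_ζ is γ + ζ. Applying (8) to Q_ζ gives g⁺ ≥ g_KS.

### 7.3 Discretized lengths: case 4

Apply Lemma 9 with I = [f,g] ∩ Δℤ and δ = 0. After lumping, we may assume that s(W_v^0) ≥ c for all v, and that the models are κ-regular. An edge of length t has d-length t|tr Q|.

Put β = c/2 and η = cκ/8. Take N as in (1) and 𝒜 = [N]². Choose λ and ε as in (4), with 8qε/λ < Δ|tr Q|.

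We use a different message rule. Leaves are encoded as before. When Z = {X,Y} is formed, we assign lengths to the top two edges of X and of Y, if these are not leaves. Their lower edges received lengths when X and Y were formed. For X = {X′,X″}, estimate the d-length of the edge above X′ by

$$\tfrac12\hat\Gamma[P,P'|X'',Y]\quad\text{if }X'=\{P,P'\},\qquad \tfrac12\log\frac{\big(\prod_i\pi_i\big)\,\Phi(X'',Y)}{\Phi(X',X'')\,\Phi(X',Y)}\quad\text{if }X'\text{ is a leaf}.$$

Divide by |tr Q| and round to the nearest element of I. If the expression is undefined, use min I.

With these lengths, compute at each site the posterior of the root state of X given its leaves, by the usual recursion on the tree. Do the same for Y. The message m_Z records the two cells containing these posteriors. This rule is equivariant.

For an internal vertex v ≠ ρ, consider the statistic that this rule computes for T_v when it uses the true lengths. It is a fixed function of a single site. Call its channel V_v. By (1), some garbling of V_v is within 2η/κ = c/4 of W_v^0. Hence s(V_v) ≥ 3c/4. By Hoeffding's inequality, for k ≥ C log n, with probability at least 1 − 1/(2n) the empirical channel of this fixed statistic is within c/4 of V_v for every v.

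Assume this event and ℰ. We prove by induction on the height t of v that T_v ∈ 𝒫_t, that the lengths assigned in forming T_v are correct, and that s(Ŵ_v) ≥ β if v ≠ ρ. This is clear at leaves.

For an internal vertex, Proposition 7(b) gives T_v ∈ 𝒫_t. As in its proof, all values of Φ in the length estimates are at least λ. At a leaf we have ω² = ∏π_i. So by (3) and (5), each estimate has error at most 4qε/λ < Δ|tr Q|/2, and rounding is exact. The message therefore equals the fixed statistic, which gives s(Ŵ_v) ≥ c/2. Proposition 7(a) completes the proof of part (a).

### 7.4 The lower bound

Let g > g_rec, and put θ = e^{−γg}. By (8), 2θ² < 1. Let χ(W) = E‖ℓ−**1**‖², where ℓ is the likelihood vector from §7.1 and the norm is that of L²(π). Constants C below depend only on Q and g. Since ℓ is bounded and ‖W_i−W_j‖₁ = E|ℓ_i−ℓ_j|,

$$\operatorname{adv}(W)^2/C\le\chi(W)\le C\operatorname{adv}(W).$$

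Let W′ = (e^{gQ}W)⊗(e^{gQ}W), and let y and z be independent copies of e^{gQ}ℓ − **1**. They are bounded, have mean zero, and satisfy E‖y‖² ≤ θ²χ(W). The quantity 1 + ⟨y,z⟩ is bounded away from zero. Expanding, and using E⟨y,z⟩ = 0,

$$\chi(W')=\mathbb E\,\frac{\|y+z+y\circ z-\langle y,z\rangle\mathbf 1\|^2}{1+\langle y,z\rangle}\le 2\,\mathbb E\|y\|^2+C\,\mathbb E\|y\|^2\,\mathbb E\|z\|\le2\theta^2\chi(W)+C\chi(W)^{3/2}.$$

So once χ is small enough, it decays geometrically under this recursion.

Since g > g_rec, there is a finite tree S with lengths in (0,g] whose root channel has χ this small. Let f be its shortest length. Attach a copy of S to each leaf of a complete binary tree of depth h with all lengths g. The resulting number n of leaves is a constant times 2^h. Each of the four subtrees at depth two has adv ≤ Cn^{−2α}, for some α > 0.

The law of one site is therefore within Cn^{−2α}, in total variation, of the product of its marginals on these four subtrees. Exchanging two non-sibling subtrees changes T̄ but preserves this product law. The laws of k sites under the two trees are thus within Ckn^{−2α} of each other. For k < n^α and large n, no method succeeds with probability 2/3 on both. ∎

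## 8. Proof of Theorem 4

Roch's averaging identity works because the correlation matrices form a Gram matrix of the data. We show that, for k = O(log n), this Gram matrix determines the sites up to order with high probability. The argument is in the style of [Odl88, SHL13]. It suffices, because our algorithms do not depend on the order of the sites.

Let Ξ be the nq × k matrix whose entry ((a,i),j) indicates that leaf a has letter i at site j. The blocks of ΞΞ^⊤/k are the leaf correlation matrices. So they determine the column space of Ξ.

Condition on all internal sequences. Let ξ_a ∈ {0,1}^k be row (a,1) of Ξ. All entries of these rows are now independent, and each takes either value with probability at least κ.

For any fixed z ≠ 0, we have Pr(ξ_a·z ≠ 0) ≥ κ. So each new row escapes any given proper subspace with probability at least κ. Split the first ⌊n/2⌋ leaves into k groups. It follows that their rows have rank k, except with probability at most k(1−κ)^{⌊n/(2k)⌋}.

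Given these rows, and assuming rank k, at most 2^k vectors z satisfy ξ_a·z ∈ {0,1} for all of them. Suppose such a z has two nonzero coordinates z₁ and z₂. The numbers 0, z₁, z₂, z₁+z₂ take at least three distinct values. So each remaining leaf independently has ξ_a·z ∉ {0,1} with probability at least κ². All such z are eliminated, except with probability at most 2^k(1−κ²)^{n/2}.

Thus, with probability 1 − e^{−Ω(n/log n)}, the matrix Ξ has rank k, and its columns are the only nonzero 0/1 vectors in its column space. To find them, choose k coordinates onto which this space projects bijectively, and try all 2^k = n^{O(1)} assignments of zeros and ones. ∎
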